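\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pr}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\La}{\Lambda}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\gf}{\mathfrak g}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rs}{\mathrm R_{scal}}
\newcommand{\n}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Weak-strong uniqueness in general relativity]{Weak-strong uniqueness in general relativity\\ at the level of bounded $L^2$ curvature}
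\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the uniqueness problem left open by the bounded $L^2$ curvature theorem. For small maximal initial data on $\R^3$ with curvature in $L^2$, we show that in the maximal, spatially harmonic gauge the solution of the Einstein vacuum equations is unique among all weak solutions of finite energy which stay uniformly close to the Minkowski metric, and that it is H\"older stable in the energy norm. In particular, uniqueness holds without further conditions in $H^2$, and even in $H^s$ for every $s>3/2$. \newline
The ingredients are the plane wave parametrix of Klainerman, Rodnianski and Szeftel, conservation of mass, and an iteration of Yudovich type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the uniqueness problem}
Write a Lorentzian metric on $[0,T]\times\R^3$ in terms of a lapse $n$, a shift $\beta$ and Riemannian metrics $g$ on the slices $\Sigma_t$,
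\[
\mathbf g=-n^2dt^2+g_{ab}(dx^a+\beta^adt)(dx^b+\beta^bdt),
\]
and let $k$ be the second fundamental form of $\Sigma_t$. We work with maximal slices and harmonic coordinates on them, that is,
\begin{equation}\label{gauge}
\tr_gk=0,\qquad \pr_a\gf^{ab}=0,\qquad\text{where }\gf^{ab}:=\sqrt g\,g^{ab},\quad \sqrt g:=\sqrt{\det g}.
\end{equation}
The vacuum equations $\mathbf{Ric}=0$ then consist of the constraint equations
\begin{equation}\label{constraints}
\Rs=|k|_g^2,\qquad \Div_gk=0,
\end{equation}
and the evolution equations
\begin{equation}\label{adm}
(\pr_t-\mathcal L_\beta)g=-2nk,\qquad(\pr_t-\mathcal L_\beta)k=-\nabla^2n+n(\Ric-2k\cdot k).
\end{equation}

Existence and uniqueness for smooth data go back to Choquet-Bruhat \cite{CB}. For $(g,k)\in H^s\times H^{s-1}$ with $s>5/2$ the metric is Lipschitz and energy estimates suffice, see \cite{HKM}, \cite{AM} and \cite{PR}. Klainerman-Rodnianski \cite{KR} and Smith-Tataru \cite{ST} reached $s>2$ in wave coordinates, and Wang \cite{Wa} did so in an elliptic gauge. The uniqueness statement of \cite{ST} applies to solutions with $\pr\mathbf g\in L^2_tL^\infty_x$. At $s=2$ this bound fails already for linear waves, and wave coordinates do not preserve the regularity of the data \cite{EL}.

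\subsection{The bounded $L^2$ curvature theorem}
The case $s=2$ is the subject of the following theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}, \cite{Sz1}, \cite{Sz2}. The details that we need are collected in Theorem \ref{KRS2}.

\begin{theorem}[The bounded $L^2$ curvature theorem, version 1]\label{KRS1}
Consider smooth, asymptotically flat, maximal data on $\R^3$ with volume radius at least $1/2$ and
\[
\n{\Ric}_{L^2}+\n{k}_{L^2}+\n{\nabla k}_{L^2}\le\ep .
\]
If $\ep$ is small, the development contains a smooth maximal foliation $(\Sigma_t)_{0\le t\le1}$ on whose leaves these norms are $O(\ep)$.
\end{theorem}

This is an a priori estimate for smooth solutions. The same is true of its spacelike-characteristic version by Czimek and Graf \cite{CG}; see also \cite{CW} for recent work on the maximality assumption. By compactness one obtains solutions for data which are merely in $H^2\times H^1$. However, none of these works estimates the difference of two solutions. They leave open whether two approximations of the same data lead to the same spacetime, and whether there are further solutions which are not limits of smooth ones.

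\subsection{Weak-strong uniqueness}
We answer both questions. The equations make sense for bounded metrics with square integrable first derivatives, as in \cite{GT}. We call such solutions \emph{weak}, see Definition \ref{DEFweak}. Our result is stated precisely in Theorem \ref{MAIN}.

\begin{theorem}[Main theorem, version 1]\label{MAIN1}
Let $(g_0,k_0)$ satisfy \eqref{gauge} and \eqref{constraints}, with $g_0$ tending to the Euclidean metric at infinity and $(\pr g_0,k_0)$ small in $H^1(\R^3)$. Then:
\begin{enumerate}
\item {\bf Uniqueness.} Among the weak solutions on $[0,1]\times\R^3$ in the gauge \eqref{gauge} which are close to the Minkowski metric in $L^\infty$, exactly one has data $(g_0,k_0)$. Its curvature is bounded in $L^2(\Sigma_t)$.
\item {\bf Stability.} Any weak solution in this class whose data lie at distance $\rho\le1$ from $(g_0,k_0)$ in $\dot H^1\times L^2$ stays at distance $O(\rho^\alpha)$ from it, for a universal $\alpha>0$.
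\end{enumerate}
\end{theorem}

{\em Remarks.}
\begin{enumerate}
\item The competing solution has one derivative less than in Theorem \ref{KRS1}. We assume no Strichartz bound or energy inequality for it, nor that it is a limit of smooth solutions.
\item For competitors in $L^\infty_tH^s$ with $s$ above the scaling exponent $3/2$, closeness to the Minkowski metric need not be assumed, see Corollary \ref{COR}.
\item By interpolation, the solutions of Theorem \ref{KRS1} depend H\"older continuously on their data in $H^s$ for $1\le s<2$.
\item The theorem concerns the small data setting of Theorem \ref{KRS1} and the gauge \eqref{gauge}. We make no claim about other gauges, or about existence for data of merely finite energy.
\end{enumerate}

\subsection{Ideas of the proof}
Our argument resembles the method of \cite{CG}. There the foliation under study is too poorly controlled for its normal to serve as a multiplier. Czimek and Graf therefore use Theorem \ref{KRS1} to produce a \emph{background} foliation. They take the multiplier from the background, absorb the errors with the estimates that come with it, and recover the unknown geometry on each leaf from elliptic equations. We compare two solutions in a similar way. The background is the solution with bounded $L^2$ curvature, the multiplier is its time translation, and the weak solution enters only through its mass and its equations.

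The resulting identity is a relative energy identity in the sense of Leray \cite{Le} and Dafermos \cite{Da}. Its quadratic part is the canonical energy of \cite{HW}, whose positivity near flat space was observed in \cite{BD}. It does not close by itself, because it pairs the curvature of the background with the undifferentiated difference $w$ of the solutions. Suppose that $w$ has size $\La^{-1}$ in energy. We show that below frequency $\La$ the self-interaction of $w$, although only in $L^1_x$, is just admissible for the endpoint Strichartz estimate on the background, which loses a factor $(\log\La)^{1/2}$. We also show that the background is log-Lipschitz in space. Hence $w$ grows by at most a constant factor over a time of order $1/\log\La$. As in Yudovich's theorem \cite{Yu}, these times have a divergent sum over dyadic $\La$.

\section{Geometric setup and main results}

\subsection{Notation}
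We write $\pr$ for spatial coordinate derivatives, a dot for $\pr_t$, $\n{\cdot}_r$ for the norm of $L^r(\R^3)$, and $\dot H^1:=\{\phi\in L^6:\pr\phi\in L^2\}$. Implicit constants are universal. With $e$ the Euclidean metric, set
\[
N:=(n,\beta),\quad u:=(g,N),\quad u_*:=(e,1,0),\quad p:=-2\sqrt g\,k,\quad U:=(\pr u,p).
\]
The letter $m$ denotes a smooth matrix-valued function of $u$ which may change from term to term. Thus $mUU$ is a quadratic form in $U$.

Let $P_{\le j}=\chi(2^{-j}D)$, $j\ge0$, where $\chi$ is smooth, radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $P_0=P_{\le0}$, $P_j=P_{\le j}-P_{\le j-1}$, $F_{\le j}=P_{\le j}F$ and $F_{>j}=F-F_{\le j}$. We use a norm of the type introduced by Vishik \cite{Vi},
\[
\n F_V:=\sup_{j\ge0}\frac1{1+j}\sum_{i\le j}\n{P_iF}_\infty .
\]

\subsection{Weak solutions}
\begin{definition}[Admissible data]
A pair $(g,k)$ is \emph{admissible} if $g$ is uniformly positive, $g-e\in\dot H^1\cap L^\infty$, $k\in L^2$, and \eqref{gauge}, \eqref{constraints} hold in distributions. It is \emph{regular} if moreover $\langle x\rangle^{|\alpha|}\pr^\alpha(\pr g,k)\in L^2$ for every multi-index $\alpha$.
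\end{definition}

Regular data are asymptotically flat in the sense used in \cite{CG}. We recall the Hamiltonian form of the equations, see for instance \cite{Ba}. Let $\pi^{ab}=-\sqrt g(k^{ab}-g^{ab}\tr_gk)$ and $y=(g,\pi,N)$. Write $\sqrt g\,\Rs=\pr_aY^a+q$, where $Y^a=\sqrt g\,g^{ab}g^{cd}(\pr_cg_{bd}-\pr_bg_{cd})$ and $q$ is quadratic in $\pr g$. Define
\[
H(y):=\int_{\R^3}\frac n{\sqrt g}\Big(|\pi|_g^2-\frac12(\tr_g\pi)^2\Big)-nq+Y^a\pr_an+\pi^{ab}(\mathcal L_\beta g)_{ab}.
\]
The integrand is of the form $mUU$ and is linear in $N$. Under \eqref{gauge}, equations \eqref{constraints} and \eqref{adm} say that
\begin{equation}\label{ham}
DH(y)\xi=\langle\dot g,\xi_\pi\rangle-\langle\dot\pi,\xi_g\rangle\qquad\text{for all }\xi=(\xi_g,\xi_\pi,\xi_N)\in C_c^\infty .
\end{equation}
The constraints correspond to the variations $\xi_N$.

\begin{definition}[Weak solution]\label{DEFweak}
A \emph{weak solution} on $[0,T]$ is a distributional solution of \eqref{gauge} and \eqref{ham} with $g$ uniformly positive,
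\[
u-u_*\in L^\infty_t(\dot H^1\cap L^\infty),\qquad k\in L^\infty_tL^2,
\]
and with admissible data at $t=0$.
\end{definition}

For such a solution $\dot g\in L^\infty_tL^2$ and $\dot\pi\in L^\infty_t(\pr L^2+L^1)$. Hence $(\pr g,\pi)$ is weakly continuous in $L^2$, which gives meaning to the data. By approximation, for almost every $t$ the identity \eqref{ham} holds for all $\xi_u:=(\xi_g,\xi_N)\in\dot H^1\cap L^\infty$ and $\xi_\pi\in L^2$.

\begin{lemma}[Reduced equations]
Set $c:=n/\sqrt g$ and $d^{ab}:=n\gf^{ab}$. A weak solution satisfies, componentwise,
\begin{align}
\dot g&=\beta^a\pr_ag+cp+m\pr\beta,\label{red1}\\
\dot p&=\pr_a(\beta^ap+d^{ab}\pr_bg)+\pr(m\pr n)+mUU,\label{red2}\\
\pr_a(\gf^{ab}\pr_bN)&=mUU.\label{red3}
\end{align}
\end{lemma}

\begin{proof}
The first two equations are \eqref{adm} combined with the formula
\begin{equation}\label{ricci}
-2\Ric_{ij}=\pr_a(g^{ab}\pr_bg_{ij})+m\,\pr g\,\pr g
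\end{equation}
for harmonic coordinates. Differentiating \eqref{gauge} in time gives
\begin{equation}\label{lapse}
\pr_a(\gf^{ab}\pr_bn)=n\sqrt g\,|k|_g^2,\qquad\pr_a(\gf^{ab}\pr_b\beta^c)=2\pr_a(n\sqrt g\,k^{ac}),
\end{equation}
and the last expression is of the form $mUU$ since $\Div_gk=0$. These standard computations only multiply the equations by functions of $u$, and the equation for $\dot\pi$ only by functions of $g$. They remain valid for weak solutions. Indeed, bounded functions with derivatives in $L^2$ multiply $\pr L^2+L^1$ subject to the Leibniz rule, and $\dot g\in L^2$.
\end{proof}

\subsection{Strong solutions}
The principal part of \eqref{red1}-\eqref{red2} is the system
\begin{equation}\label{wave}
\dot\phi=\beta^a\pr_a\phi+c\psi+G_1,\qquad\dot\psi=\pr_a(\beta^a\psi+d^{ab}\pr_b\phi)+G_2 .
\end{equation}
For $G_1=G_2=0$ this is the scalar wave equation $\Box_{\mathbf g}\phi=0$.

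\begin{definition}[Strong solution]\label{DEFstrong}
A weak solution on $[0,1]$ is \emph{strong of size $\ep$} if it has the following two properties.
\begin{enumerate}
\item With $a(t):=\n{U(t)}_V+\n{\dot u(t)}_V$,
\begin{equation}\label{S1}
\n U_{L^\infty_tH^1}+\n{\dot U}_{L^\infty_tL^2}+\n a_{L^2_t}\les\ep .
\end{equation}
\item Let $j\ge4$ and $I=[t_0,t_1]\subset[0,1]$. If $(\phi,\psi):I\to L^2$ is Lipschitz, has Fourier support in $2^{j-3}\le|\xi|\le2^{j+3}$ and solves \eqref{wave}, then
\begin{equation}\label{S2}
\n\phi_{L^2_IL^\infty}\les j^{1/2}\big(\n{(\pr\phi,\psi)(t_0)}_2+\n{(\pr G_1,G_2)}_{L^1_IL^2}\big).
\end{equation}
\end{enumerate}
\end{definition}

\subsection{Main result}
\begin{theorem}[Main theorem, version 2]\label{MAIN}
There are universal constants $\ep_0,\ep_1,\alpha>0$ with the following property. Let $(g_0,k_0)$ be admissible with $\n{(\pr g_0,k_0)}_{H^1}\le\ep\le\ep_0$. Then there is a strong solution $u$ of size $\ep$ with these data. Moreover, let $\tilde u$ be a weak solution on $[0,T]$, $T\le1$, such that
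\[
\n{\tilde u-u_*}_{L^\infty}\le\ep_1,\qquad\rho:=\n{(\pr\tilde g,\tilde k)(0)-(\pr g_0,k_0)}_2\le1 .
\]
Then
\begin{equation}\label{stab}
\n{\tilde U-U}_{L^\infty([0,T],L^2)}\les\rho^\alpha .
\end{equation}
In particular, $\tilde u=u$ if the data coincide.
\end{theorem}

\begin{corollary}[Unconditional uniqueness]\label{COR}
Let $\tilde u$ be a weak solution, of any size, with data $(g_0,k_0)$. If $(\pr\tilde g,\tilde k)\in C_t(L^2\cap L^r)$ for some $r>3$, then $\tilde u=u$. This applies whenever $(\pr\tilde g,\tilde k)\in L^\infty_tH^{s-1}$ for some $s>3/2$.
\end{corollary}

\subsection{Proof of the main theorem}
We reduce the proof to three propositions.

\medskip
{\bf Step 1.} \emph{The background.} The next result is proved in Section \ref{SECback}.

\begin{proposition}[Regular solutions are strong]\label{PROPback}
Regular data with $\n{(\pr g,k)}_{H^1}\le\ep$, for $\ep$ small, give rise to a strong solution of size $\ep$.
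\end{proposition}

{\bf Step 2.} \emph{Two comparison estimates.} Let $u$ be any strong solution of size $\ep\ll\ep_1\ll1$, and let $\tilde u$ be as in Theorem \ref{MAIN}. For an expression $A$ in the solution write $\delta A:=\tilde A-A$, and put
\[
w=(\gamma,\nu):=(\delta g,\delta N),\qquad f:=\delta U .
\]
The \emph{mass} $M(g,\pi)$ is the value of $H$ for $N=(1,0)$. Let $M$ and $\tilde M$ be the masses of the two initial data sets. Define
\begin{gather*}
\EE(t):=\tilde M-M-DH(y(t))(\gamma,\delta\pi,0),\\
\sigma_0(t):=\sup_{j\ge0}2^{-3j/4}\n{P_j(\pr\gamma,\delta p)}_2,\qquad\omega_j(t):=\sum_{1\le i\le j}\n{P_iw}_4 .
\end{gather*}
Below, $J\ge4$ is an integer, $\La:=2^J$ and $I=[t_0,t_1]\subset[0,T]$. The following propositions are proved in Sections \ref{SECenergy} and \ref{SEClow}.

\begin{proposition}[Relative energy estimate]\label{PROPenergy}
The function $\EE$ is continuous and nonnegative. It satisfies $\EE(0)\les\rho^2$, $\EE\les1$, $\n{(\pr\gamma,\delta p)}_2^2\les\EE$ for all $t$, and $\n f_2^2\les\EE$ for almost all $t$. If $\EE\le\La^{-2}$ on $I$, then
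\begin{equation}\label{energy}
\La^2\sup_I\EE\le\La^2\EE(t_0)+C\ep+C\int_I\big(J(1+a)+\La^3\omega_J^2\big)dt .
\end{equation}
\end{proposition}

\begin{proposition}[Low frequency estimate]\label{PROPlow}
Let $\eta,\theta>0$ be sufficiently small and $\ep\le\eta$. If $\EE\le\eta^2\La^{-2}$ on $I$ and
\begin{equation}\label{short}
J\int_I(1+a)\,dt\le\theta^2,
\end{equation}
then
\begin{equation}\label{low}
\sup_I\sigma_0+(J\La)^{-1/4}\n{\omega_J}_{L^4_I}\les\sigma_0(t_0)+\La^{-3/4}\sup_I\EE^{1/2}.
\end{equation}
\end{proposition}

{\bf Step 3.} \emph{Iteration.} Fix $\eta$, and then take $\theta,\ep_0\ll\eta^2$. Say that $(\mathrm H_J)$ holds at time $t$ if
\[
\EE(t)\le\tfrac14\eta^22^{-2J},\qquad\sigma_0(t)\le2^{-7J/4}.
\]
Assume $(\mathrm H_J)$ at $t_0$ and \eqref{short}. As long as $\EE\le\eta^2\La^{-2}$, estimate \eqref{low} gives $\sigma_0\les\La^{-7/4}$ and
\[
\int\La^3\omega_J^2\,dt\les(J|I|)^{1/2}\le\theta .
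\]
Then \eqref{energy} gives $\La^2\EE\le\eta^2/4+C\ep+C\theta\le\eta^2/2$. By continuity these bounds hold on all of $I$. Hence $(\mathrm H_{J-j_0})$ holds on $I$, for a universal integer $j_0\ge1$.

If $\rho\ll2^{-2J_0}$, then $(\mathrm H_{J_0})$ holds at $t=0$. Apply the above with $J=J_0,J_0-j_0,\dots$ on consecutive intervals with equality in \eqref{short}, until either $T$ is reached or $J<\kappa J_0$. Here $\kappa>0$ is small and $J_0$ is large depending on $\kappa$. If $T$ were not reached, then
\[
1+C\ep\ge\int_0^T(1+a)\,dt\ge\sum\frac{\theta^2}J\ge\frac{\theta^2}{2j_0}\log\frac1\kappa ,
\]
which is false for a suitable universal $\kappa$. Thus $\EE\les2^{-2\kappa J_0}$ on $[0,T]$. Taking $J_0$ as large as $\rho$ permits proves \eqref{stab} for small $\rho$, including $\rho=0$. For the remaining $\rho$ use $\EE\les1$.

\medskip
{\bf Step 4.} \emph{Existence.} By Lemma \ref{LEMdense}, $(g_0,k_0)$ is a limit of regular data. Let $u_l$ be the corresponding strong solutions. By Step 3, $(U_l)$ is a Cauchy sequence in $L^\infty_tL^2$. The limit is a weak solution, and it satisfies \eqref{S1} by lower semicontinuity. For fixed $(\phi,\psi)$ as in Definition \ref{DEFstrong}, the sources $(\pr G_1,G_2)$ computed with $u_l$ converge in $L^1_IL^2$ to those computed with $u$. So \eqref{S2} persists, and $u$ is strong. Step 3 now applies to $u$, and Theorem \ref{MAIN} follows.\qed

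\begin{proof}[Proof of Corollary \ref{COR}]
We may take $r$ close to $3$. Let $[0,t_1]$ be the largest interval on which $(\tilde g,\tilde k)=(g,k)$, and suppose $t_1<T$. On a slightly larger interval $(\pr\tilde g,\tilde k)=O(\ep)$ in $L^2\cap L^r$, so $\tilde g-e=O(\ep)$ in $L^\infty$. By \eqref{lapse} and elliptic estimates, $\pr\tilde N=O(\ep\n{\tilde n}_\infty)$ in $L^2\cap L^r$. Hence $\n{\tilde u-u_*}_\infty\les\ep$ there, and Theorem \ref{MAIN} gives a contradiction. So $t_1=T$, and \eqref{lapse} gives $\tilde N=N$. The last assertion follows by interpolation, since $(\pr\tilde g,\tilde\pi)$ is Lipschitz in time with values in $H^{-2}$.
\end{proof}

\subsection{Organisation of the paper}
\begin{itemize}
\item Section \ref{SECpre} contains calculus inequalities and the results that we quote.
\item Sections \ref{SECback}, \ref{SECenergy} and \ref{SEClow} prove Propositions \ref{PROPback}, \ref{PROPenergy} and \ref{PROPlow}.
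\item Appendix \ref{APP} treats the approximation of data and the harmonic coordinates.
\end{itemize}

\section{Calculus inequalities and prerequisite results}\label{SECpre}

\subsection{Calculus on $\R^3$}
\begin{lemma}\label{LEMV}
We have $\n F_V\les\n F_\infty$, $\n F_V\les\n F_6+\n{\pr F}_3$, and
\[
\n{hF}_V\les(\n h_\infty+\n{\pr h}_6)\n F_V .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from Bernstein's inequality. For the third, normalise $h$, which is then bounded in $C^{1/2}$. So $\n{P_i(hP_lF)}_\infty\les\n{P_lF}_\infty$, with an extra factor $2^{-\max(i,l)/2}$ if $|i-l|>3$. Now sum, using $\n{P_lF}_\infty\le(1+l)\n F_V$.
\end{proof}

Suppose that \eqref{S1} holds, and set $b_j:=\min\{(1+j)a,\ \ep2^{j/2}\}$. Let $m=m(u)$, and let $F=mU$ or $F=m\dot u$. Since $\pr m$ is of the form $mU$, Lemma \ref{LEMV} and Bernstein's inequality give
\begin{equation}\label{calc}
\n{F_{\le j}}_\infty+2^j\n{m_{>j}}_\infty\les b_j,\qquad\n{F_{>j}}_2+2^j\n{m_{>j}}_2\les\ep2^{-j}.
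\end{equation}

\subsection{The bounded $L^2$ curvature theorem}
Let $T$ now denote the future unit normal of the foliation and $\mathbf D$ the spacetime connection.

\begin{theorem}[The bounded $L^2$ curvature theorem, version 2]\label{KRS2}
Consider regular data with $\n{(\pr g,k)}_{H^1}\le\ep$, for $\ep$ small. The development contains a region $\MM$ with a smooth maximal foliation $(\Sigma_t)_{0\le t\le1}$, with $n\to1$ at infinity, and the following holds.
\begin{enumerate}
\item {\bf Bounds.} $\n{(\Ric,k,\nabla k)}_{L^\infty_tL^2}+\n{(n-1,\nabla n)}_{L^\infty}\les\ep$. The curvature, $k$, $\nabla n$ and all their covariant derivatives lie in $L^\infty_tL^2$.
\item {\bf Optical functions.} For each $s\in[0,1]$ and each sign there is a family $v(\cdot,\omega)$, $\omega\in\Sp$, of solutions of the eikonal equation on $\MM\cap\{t\ge s\}$. It satisfies $|\nabla v|\approx1$, and $\n{\nabla^2v}_{L^4}\les1$ on each level set of $v$. For dyadic $\lambda\ge1$ and $x\in\Sigma_t$, $x'\in\Sigma_{t'}$,
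\begin{equation}\label{disp}
\int_{\Sp}\frac{d\omega}{1+\lambda^2|v(x,\omega)-v(x',\omega)|^2}\les\frac1{1+\lambda|t-t'|}.
\end{equation}
\item {\bf Representation formula.} A finite energy solution of $\Box_{\mathbf g}\phi=0$ can be written as
\begin{equation}\label{rep}
\phi=\int_Z1_{t\ge s_z}\int_{\Sp}\Psi_z(v_z,\omega)\,d\omega\,dz .
\end{equation}
Here $Z$ is a measure space, $v_z$ is one of the families in (2) with $s=s_z$, and $\int_Z\n{\Psi_z}_{L^2(\R\times\Sp)}dz\les\n{(\nabla\phi,T\phi)}_{L^2(\Sigma_0)}$.
\item {\bf Connection.} There is an orthonormal frame $e_0=T,e_1,e_2,e_3$ whose coefficients $(A_a)_{\mu\nu}=\mathbf g(\mathbf D_{e_a}e_\nu,e_\mu)$, $a=1,2,3$, satisfy $\n A_{L^\infty_tL^6}\les\ep$ and
\begin{equation}\label{repA}
A_a=E_a+\int_Z1_{t\ge s_z}\int_{\Sp}\epsilon_{abc}\,e_b(v_z)\,\Psi_{z,c}(v_z,\omega)\,d\omega\,dz ,
\end{equation}
where $\n E_{L^2_tL^\infty}+\int_Z\n{\Psi_z}_{L^2(\R\times\Sp)}dz\les\ep$. Up to sign, $k_{ab}=(A_a)_{0b}$.
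\end{enumerate}
\end{theorem}

{\em Remarks.} We use the numbering of the arXiv versions.
\begin{enumerate}
\item Part (1) is the small data theorem of \cite{KRS}, in the form quoted in \cite[Section 3]{CG}.
\item The optical functions are constructed in \cite{Sz1}, and their properties are listed in \cite[Section 2]{Sz2}. The bound \eqref{disp} is proved in \cite[Section 4]{Sz2}, where it yields the dispersive estimate.
\item Part (3) is \cite[Theorems 10.3 and 10.8]{KRS}, written with the profiles $\Psi(v,\omega)=\int_0^\infty e^{i\lambda v}f(\lambda\omega)\lambda^2d\lambda$. The space $Z$ accounts for the two half-waves, the iteration and the Duhamel integrals.
\item Part (4) is the decomposition $A=\mathrm{curl}\,B+E$ of \cite[Lemma 6.5]{KRS}. The representation formula is applied to $B$ at the level of two derivatives, by means of \cite[Section 6 and Proposition 7.4]{KRS}. This is the form in which $A$ is used in \cite[Section 11]{KRS}.
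\end{enumerate}

The following two lemmas are proved in Appendix \ref{APP}.

\begin{lemma}[Density of regular data]\label{LEMdense}
Admissible data with $\n{(\pr g,k)}_{H^1}$ small are limits of regular data in this norm.
\end{lemma}

\begin{lemma}[Harmonic coordinates]\label{LEMharm}
In Theorem \ref{KRS2}, the initial coordinates extend to coordinates on $\MM$ in which \eqref{gauge} holds, $u-u_*\in\dot H^1$, $U$ is smooth in $t$ with values in every $H^r$, and $\n U_{L^\infty_tH^1}\les\ep$.
\end{lemma}

\section{Estimates on the background}\label{SECback}
We prove Proposition \ref{PROPback}, working in the coordinates of Lemma \ref{LEMharm}.

\subsection{Superpositions of plane waves}
\begin{lemma}\label{LEMplane}
Let $v$ be as in Theorem \ref{KRS2}, let $X=1$ or $X=\pr v$, and let $F=\int_{\Sp}X\Psi(v,\omega)d\omega$. Then
\[
\n F_{L^2_tV}^2\les\sum_{i\ge0}\frac1{1+i}\n{P_iF}_{L^2_tL^\infty}^2\les\n\Psi^2_{L^2(\R\times\Sp)}.
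\]
\end{lemma}

\begin{proof}
The first inequality is Cauchy-Schwarz. For the second, decompose $\Psi=\sum_{l\ge0}\Psi_l$ dyadically in the frequency dual to $v$. Let $F_l$ be the corresponding pieces of $F$, and $c_l=\n{\Psi_l}_{L^2}$. We first claim that
\begin{equation}\label{maximal}
\Big\Vert\int_{\Sp}|\Psi_l(v,\omega)|\,d\omega\Big\Vert_{L^2_tL^\infty}\les(1+l)^{1/2}c_l .
\end{equation}
For a measurable amplitude $|h(t,x,\omega)|\le1$, consider the operator $\mathcal T\Psi=\int h\Psi_l(v,\omega)d\omega$. By \eqref{disp}, the kernel of $\mathcal T\mathcal T^*$ is $O(2^l(1+2^l|t-t'|)^{-1})$. So $\mathcal T\mathcal T^*:L^2_tL^1\to L^2_tL^\infty$ has norm $O(1+l)$. Choosing $h$ to cancel the phase of $\Psi_l(v,\omega)$ gives \eqref{maximal}.

Next, the coarea formula and Bernstein's inequality in $v$ bound $|\nabla^2v||\Psi_l(v,\omega)|$ in $L^4(\MM)$ by $2^{l/4}\n{\Psi_l(\cdot,\omega)}_{L^2}$. Since $\pr g\in L^\infty_tL^4$, this and \eqref{maximal} give
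\begin{equation}\label{hessian}
\Big\Vert\int_{\Sp}|\pr^2v||\Psi_l(v,\omega)|\,d\omega\Big\Vert_{L^2_tL^4}\les2^{l/4}c_l .
\end{equation}

If $l<i$, we differentiate $F_l$ once, and use \eqref{maximal}, \eqref{hessian} and Bernstein's inequality from $L^4$ to $L^\infty$. This gives
\[
\n{P_iF_l}_{L^2_tL^\infty}\les\big(2^{l-i}(1+l)^{1/2}+2^{(l-i)/4}\big)c_l .
\]
If $l>i$, write $\Psi_l=\pr_v\Phi_l$ and $X^a=X\pr_av/|\pr v|^2$. Then $X\Psi_l(v)=\pr_a(X^a\Phi_l(v))-(\pr_aX^a)\Phi_l(v)$, and in the same way
\[
\n{P_iF_l}_{L^2_tL^\infty}\les\big(2^{i-l}(1+l)^{1/2}+2^{3(i-l)/4}\big)c_l .
\]
For $l=i$ use \eqref{maximal}. Altogether $\n{P_iF}_{L^2_tL^\infty}\les(1+i)^{1/2}\sum_l2^{-|i-l|/4}c_l$, which proves the lemma.
\end{proof}

\subsection{The log-Lipschitz bound: proof of \eqref{S1}}
The coordinate components of the frame $(e_a)$ are bounded, and their gradients are $O(|A|+|\pr g|)$, hence $O(\ep)$ in $L^6$. By \eqref{repA} and Lemmas \ref{LEMV} and \ref{LEMplane},
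\[
\n A_{L^2_tV}+\n p_{L^2_tV}\les\ep .
\]
Express $\Ric$ through $A$ and insert the result in \eqref{ricci}. With the Euclidean Laplacian $\triangle$,
\[
\triangle g=\pr(hA)+\pr\big((e-g^{-1})\pr g\big)+O(|A|^2+|\pr g|^2),
\]
where $\n h_\infty+\n{\pr h}_6\les1$. The last term is $O(\ep^2)$ in $L^3$. Apply $P_i\pr\triangle^{-1}$ for $i\ge1$, and use $\n{P_0\pr g}_\infty\les\ep$. We obtain
\[
\n{\pr g}_V\les\n A_V+\ep\n{\pr g}_V+\ep ,
\]
and so $\n{\pr g}_{L^2_tV}\les\ep$. By \eqref{red3}, $\n{\pr^2N}_3\les\ep^2$, which controls $\n{\pr N}_V$.

It remains to treat the time derivatives. By \eqref{red1} and \eqref{red2}, $\n{\dot g}_V\les\n U_V$ and $\n{(\pr\dot g,\dot p)}_2\les\ep$. Differentiating \eqref{red3} gives
\[
\pr_a(\gf^{ab}\pr_b\dot N)=\pr(mUU)+mU\dot U+m\dot uUU .
\]
The last two terms are $O(\ep\n{\dot U}_2)$ in $L^{6/5}\cap L^{3/2}$. Hence $\n{\pr\dot N}_{L^2\cap L^3}\les\ep^2+\ep\n{\dot U}_2$. After absorption this bounds $\n{\dot U}_2$ and $\n{\dot N}_V$ by $C\ep$, and \eqref{S1} follows.

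\subsection{Energy and Strichartz estimates: proof of \eqref{S2}}
To use \eqref{rep} with data on an arbitrary leaf, we need the energy estimate in both time directions. We obtain it by the absorption argument of \cite{KRS} and \cite[Section 4]{CG}, written with Alinhac's weight \cite{Al}.

Let $\Box_{\mathbf g}\phi=0$, and let $Q$ be the energy-momentum tensor of $\phi$. Let $e_*$ be the supremum in time of the energy $\int_{\Sigma_t}Q_{TT}$, and let $\mathfrak d$ be the $L^1(\MM)$ norm of
\[
\mathbf D^\mu Q_{\mu T}=-k^{ab}Q_{ab}+O(|\nabla n|Q_{TT}),
\]
where the left side is the divergence of the vector field $Q(\cdot,T)$. Fix $v$ and $\omega$. Then $\mathbf Dv=\pm|\nabla v|L$ with $L$ null and $\mathbf g(L,T)=-1$. Apply the divergence theorem to $h(v)Q(\cdot,T)$, where $h$ is a bounded primitive of $|\Psi(\cdot,\omega)|^2$. This gives
\[
\int_{\MM\cap\{t\ge s\}}|\Psi(v,\omega)|^2Q_{LT}\les\n{\Psi(\cdot,\omega)}_{L^2}^2(e_*+\mathfrak d).
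\]
For a spatial vector $X$ orthogonal to $\nabla v$ we have $|Q(X,e_b)|\les|X|Q_{LT}^{1/2}Q_{TT}^{1/2}$. The plane waves in \eqref{repA} are orthogonal to $\nabla v$ in the index $a$. By Cauchy-Schwarz,
\[
\mathfrak d\les\ep e_*+\ep e_*^{1/2}(e_*+\mathfrak d)^{1/2}.
\]
Thus $\mathfrak d\les\ep e_*$, and the energies on any two leaves are comparable.

By \eqref{rep} and Lemma \ref{LEMplane} we conclude that
\[
\n{P_i\phi}_{L^2_tL^\infty}\les(1+i)^{1/2}\n{(\nabla\phi,T\phi)}_{L^2(\Sigma_s)}\qquad\text{for every }s\in[0,1].
\]
Duhamel's formula gives \eqref{S2}, and Proposition \ref{PROPback} is proved.\qed

\section{Relative energy estimates}\label{SECenergy}
We prove Proposition \ref{PROPenergy}. In this section only, we replace $p$ by $\pi$ in $U$ and $f$. We often use
\begin{equation}\label{wU}
\n{\gamma U}_2\les\ep\n{\pr\gamma}_2,\qquad\n{wU}_2\les\ep\n f_2,\qquad\n w_\infty\les\ep_1 .
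\end{equation}
By the first bound, $E:=\n{(\pr\gamma,\delta\pi)}_2^2$ is comparable to $\n{(\pr\gamma,\delta p)}_2^2$ and to $\n{(\pr\gamma,\delta k)}_2^2$. So the replacement does not affect the statement, nor \eqref{S1}.

\subsection{Conservation of mass}
Call a time \emph{good} if the data of both solutions at that time are admissible. Almost every time is good, and so is $t=0$.

\begin{lemma}\label{LEMmass}
At good times, $M(\tilde g,\tilde\pi)=\tilde M$ and $M(g,\pi)=M$.
\end{lemma}

\begin{proof}
We argue for an arbitrary weak solution. Test the Hamiltonian constraint with $\chi_R=\chi(x/R)$ and let $R\to\infty$. This gives
\[
M(g,\pi)=-\lim_{R\to\infty}\int Y^a\pr_a\chi_R .
\]
Here $Y=\ell(\pr g)+O(|g-e||\pr g|)$, with $\ell$ linear with constant coefficients. The second part contributes at most $C\n{\pr\chi_R}_3\n{g-e}_{L^6(|x|\ge R)}\n{\pr g}_2$, which tends to $0$. The contribution of $\ell(\pr g)$ has time derivative $O(\n{\pr^2\chi_R}_2\n{\dot g}_2)=O(R^{-1/2})$.
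\end{proof}

\subsection{Coercivity}
Since $H$ is linear in $N$, the constraints imply that $H(\tilde g,\tilde\pi,N)=\tilde M$ at good times, where $N$ is the lapse and shift \emph{of the background}. Likewise $H(g,\pi,N)=M$. Hence $\EE$ is the second order Taylor remainder of $H(\cdot,\cdot,N)$ at $(g,\pi)$. Using \eqref{wU} and the second variation of $\int\sqrt g\,\Rs$ at $e$, we get
\[
\EE=\n{\delta\pi}_2^2+\tfrac14\n{\pr\gamma}_2^2+O\big(\n{\tr\delta\pi}_2^2+\n{\Div\gamma}_2^2+\n{\pr\tr\gamma}_2^2+\ep_1E\big),
\]
with Euclidean traces and divergence. Taking differences in \eqref{gauge} gives
\[
\n{\tr\delta\pi}_2+\n{\Div\gamma-\tfrac12\pr\tr\gamma}_2\les\ep_1E^{1/2}.
\]
Now test the difference of the two Hamiltonian constraints with $\tr\gamma$, which is $O(\ep_1)$ in $L^\infty$. By \eqref{wU},
\[
\int\pr\tr\gamma\cdot(\Div\gamma-\pr\tr\gamma)=O(\ep_1E).
\]
Together these give $\n{\pr\tr\gamma}_2^2\les\ep_1E$. Therefore $\EE\approx E$ at good times.

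The functional $DH(y(t))$ on $\dot H^1\times L^2$ has norm $O(\ep)$ and is norm continuous in $t$, while $(\gamma,\delta\pi)$ is weakly continuous. So $\EE$ is continuous, and $E\les\EE$ at all times by lower semicontinuity. Moreover $\EE(t)\le\EE(0)+C\ep(E(0)^{1/2}+E(t)^{1/2})$, whence $\EE\les1$.

Finally, test the difference of the equations \eqref{red3} with $\nu$. For almost all $t$,
\[
\n{\pr\nu}_2^2\les\n{\gamma U}_2\n{\pr\nu}_2+\int|\nu|\big(|f|^2+|U||f|+|w||U|^2\big)\les\ep_1\n f_2^2 .
\]
Thus $\n f_2^2\les E\les\EE$.

\subsection{Proof of \eqref{energy}}
Let $P=P_{\le J}$ and $Q=1-P$. We also write $w$ for the variation $(\gamma,\delta\pi,\nu)$. Its last component is annihilated by $DH(y)$, and hence also by $D^2H(y)(\dot y,\cdot)$. By assumption $\n f_2\les\La^{-1}$. Since $DH(y)\xi=\int mU\Xi+mUU\xi_u$, where $\Xi:=(\pr\xi_u,\xi_\pi)$, estimate \eqref{calc} gives
\begin{equation}\label{trunc}
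|DH(y)Qw|\les\ep\La^{-1}E^{1/2}\les\ep\La^{-2}.
\end{equation}

The function $DH(y)Pw$ is Lipschitz in time. By \eqref{ham} for both solutions,
\[
DH(y)(P\dot\gamma,P\delta\dot\pi,0)=\langle\dot g,P\delta\dot\pi\rangle-\langle\dot\pi,P\dot\gamma\rangle=-\big(DH(\tilde y)-DH(y)\big)P\dot y .
\]
Therefore, for almost all $t$,
\begin{equation}\label{identity}
\frac d{dt}DH(y)Pw=\mathcal C-\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal C&:=D^2H(y)(\dot y,Pw)-D^2H(y)(P\dot y,w),\\
\mathcal R&:=\big(DH(\tilde y)-DH(y)-D^2H(y)(w,\cdot)\big)P\dot y .
\end{align*}
Set $B_0:=J(1+a)$ and $B:=B_0+\La^3\omega_J^2$. In view of \eqref{trunc}, it suffices to show that $|\mathcal R|+|\mathcal C|\les B\La^{-2}$.

Let $F=mU$ and $W:=|P\dot U|+|\pr PF|+\La|QF|$. Since $\dot U$ is of the form $\pr\dot u+\pr(mU)+mUU$, estimate \eqref{calc} gives
\[
\n{P\dot u}_\infty\les B_0,\qquad\n{P\dot U}_\infty+\n{\pr PF}_\infty\les\La B_0,\qquad\n{P_iF}_4\les(2^{-i}b_i)^{1/2}.
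\]
Hence $\n W_2\les1$ and $\n W_4\les(\La B_0)^{1/2}$. As $\n{P_0w}_\infty\les\La^{-1}$, it follows that
\begin{equation}\label{W}
\n{W\,P\dot u}_2\les B,\qquad\n{W\,Pw}_2\les\La^{-1}+(\La B_0)^{1/2}\omega_J\les B\La^{-1}.
\end{equation}

{\bf Estimation of $\mathcal R$.} By Taylor's formula and \eqref{wU},
\begin{align*}
|\mathcal R|&\les\int|P\dot u|\big(|f|+|w||U|\big)^2+|P\dot U||w|\big(|f|+|w||U|\big)\\
&\les B\La^{-2}+\La^{-1}\big(\n{W\,Pw}_2+\n{P\dot U}_\infty\n{Qw}_2\big).
\end{align*}
Since $\n{Qw}_2\les\La^{-2}$, this is $O(B\La^{-2})$ by \eqref{W}.

\medskip
{\bf Estimation of $\mathcal C$.} We have
\[
D^2H(y)(\xi,\xi')=\int m\,\Xi\,\Xi'+F(\xi_u\Xi'+\xi'_u\Xi)+mUU\xi_u\xi_u' .
\]
The first term contributes $\int f\,[P,m]\dot U$ to $\mathcal C$. This is $O(B\La^{-2})$, because by \eqref{calc}
\[
\n{[P,m]}_{L^2\to L^2}\les\La^{-1}\n{\pr m_{\le J}}_\infty+\n{m_{>J}}_\infty\les B\La^{-1}.
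\]
For the other terms we write $\mathcal C=D^2H(y)(Q\dot y,Pw)-D^2H(y)(Qw,P\dot y)$. Let $(\xi,\xi')$ be $(\dot y,w)$ or $(w,\dot y)$, so that $\n\Xi_2\n{\Xi'}_2\les\La^{-1}$. Then
\begin{align*}
\Big|\int F\,Q\xi_u\,P\Xi'\Big|&\les\sum_{i>J}\n{F_{\le i+2}}_\infty\n{P_i\xi_u}_2\n{\Xi'}_2\les B\La^{-2},\\
\Big|\int F\,P\xi_u'\,Q\Xi\Big|&\les\La^{-1}\n\Xi_2\big(\n{PF}_\infty\n{\Xi'}_2+\n{W\,P\xi_u'}_2\big)\les B\La^{-2},\\
\Big|\int mUU\,Q\xi_u\,P\xi_u'\Big|&\les\n U_6^2\n{Q\xi_u}_2\n{\xi_u'}_6\les\La^{-2}.
\end{align*}
In the second line we used $\n{Q(F\,P\xi_u')}_2\les\La^{-1}\n{\pr(PF\,P\xi_u')}_2+\n{QF\,P\xi_u'}_2$ and \eqref{W}. Integrating \eqref{identity} completes the proof of Proposition \ref{PROPenergy}.\qed

\section{Low frequency estimates}\label{SEClow}
We prove Proposition \ref{PROPlow}. Throughout, $\mu:=2^j$ and $m_\flat:=P_{\le\max(j-3,0)}m(u)$.

\subsection{A linear estimate}
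\begin{lemma}\label{LEMlin}
Let $j\ge4$ and $j\int_I(1+a)dt\le1$. Let $Z=(\mu\phi,\psi)$ have Fourier support in $\mu/2\le|\xi|\le2\mu$ and solve \eqref{wave} with coefficients $\beta_\flat,c_\flat,d_\flat$. If $(\mu G_1,G_2)=G'+G''+G'''$, then
\begin{multline*}
\n Z_{L^\infty_IL^2}+j^{-1/4}\mu^{-1/2}\n Z_{L^4_IL^4}\\
\les\n{Z(t_0)}_2+\n{G'}_{L^1_IL^2}+j^{1/4}\mu^{1/2}\n{G''}_{L^{4/3}_IL^{4/3}}+j^{1/2}\mu\n{G'''}_{L^2_IL^1}.
\end{multline*}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of $Z\in L^2$ with Fourier support in $\mu/8\le|\xi|\le8\mu$. Let $\widetilde P$ be a smooth radial multiplier supported there and equal to $1$ for $\mu/4\le|\xi|\le4\mu$. Project the homogeneous system orthogonally onto $\mathcal H$. The result is a linear Hamiltonian ODE for the form $\int\phi\psi'-\psi\phi'$, with Hamiltonian
\[
\int\tfrac12c_\flat\psi^2+\tfrac12d_\flat^{ab}\pr_a\phi\,\pr_b\phi+\psi\beta_\flat^a\pr_a\phi\approx\n Z_2^2 .
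\]
By \eqref{calc}, the space and time derivatives of the coefficients are $O(b)$, where $b:=j(1+a)$. So the propagator $S(t,s)$ of this ODE is uniformly bounded on $I$.

Let $\n{Z_0}_2=1$ and $(\mu\phi',\psi'):=\widetilde PS(t,t_0)Z_0$. Commuting with $\widetilde P$ shows that $(\phi',\psi')$ solves the truncated system with sources of frequency $O(\mu)$ and of size $O(b)$ in $L^2$. To pass to the exact coefficients, note that by \eqref{calc}, for $h$ of frequency $O(\mu)$,
\[
\n{\pr((m-m_\flat)h)}_2\les b\n h_2+\n{(\pr m)_{\le2j}}_\infty\n h_2+\n{(\pr m)_{>2j}}_2\n h_\infty\les b\n h_2 .
\]
Hence \eqref{S2} gives $\n{\phi'}_{L^2_IL^\infty}\les j^{1/2}$.

We claim that also $\n{\psi'}_{L^2_IL^\infty}\les j^{1/2}\mu$. If $|I|\le\mu^{-1}$, this follows from Bernstein's inequality. Otherwise divide $I$ into intervals $I'$ of length about $\mu^{-1}$. The truncated system and Bernstein's inequality give
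\[
\n{\dot\phi'-\psi'}_\infty+\mu^{-1}\n{\dot\psi'}_\infty\les\ep\n{\psi'}_\infty+\mu\n{\phi'}_\infty+\mu^{1/2}b .
\]
Compare $\psi'$ with its average against a bump function on $I'$, and integrate $\dot\phi'$ by parts in this average. We find
\[
\sup_{I'}\n{\psi'}_\infty\les\mu\int_{I'}\big(\ep\n{\psi'}_\infty+\mu\n{\phi'}_\infty+\mu^{1/2}b\big)dt .
\]
After absorbing the first term, $\n{\psi'}_{L^2_{I'}L^\infty}\les\mu\n{\phi'}_{L^2_{I'}L^\infty}+\mu\int_{I'}b$. Summation proves the claim.

By interpolation with the energy bound,
\[
\n{\widetilde PS(\cdot,t_0)Z_0}_{L^2_IL^\infty}\les j^{1/2}\mu,\qquad\n{\widetilde PS(\cdot,t_0)Z_0}_{L^4_IL^4}\les j^{1/4}\mu^{1/2}.
\]
Since $S$ preserves the symplectic form, the dual estimates bound $\int_IS(t_0,s)\widetilde PG(s)ds$ in $\mathcal H$ by the norms of $G'$, $G''$, $G'''$ in the statement. The given $Z$ solves the projected ODE with source $(\mu G_1,G_2)=\widetilde P(G'+G''+G''')$. The lemma now follows from Duhamel's formula and the Christ-Kiselev lemma \cite{CK}. The latter applies because the time exponents $1,4/3,2$ of the sources are all less than $4$.
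\end{proof}

\subsection{Paralinearisation}
Fix a time at which $\n f_2\les\eta\La^{-1}$ and \eqref{red3} holds, and let $0\le j\le J$. Set
\[
\sigma:=\La^{-3/4}\n f_2+\sup_{i\ge0}2^{-3i/4}\n{P_if}_2,\qquad R:=U_{>j}+f .
\]
Then $\tilde U=U_{\le j}+R$, and
\begin{equation}\label{basic}
\begin{gathered}
\n{f_{\le j+3}}_2\les\mu^{3/4}\sigma,\qquad\n{w_{>j}}_2\les\mu^{-1/4}\sigma,\qquad\n{P_0w}_\infty\les\sigma,\\
\omega_j\les\mu^{1/2}\sigma,\qquad\n f_2^2\les\eta\mu^{-1/4}\sigma,\qquad\n R_2\les\eta\mu^{-1}.
\end{gathered}
\end{equation}
Call a function \emph{acceptable} if it is a sum $G'+G''+G'''$ with
\begin{equation}\label{acc}
\n{G'}_2\les(\eta+b_j)\mu^{3/4}\sigma,\qquad\n{G''}_{4/3}\les\eta\,\omega_j,\qquad\n{G'''}_1\les\eta\mu^{-1/4}\sigma .
\end{equation}
This property is preserved by pointwise domination and by convolution with kernels bounded in $L^1$. Splitting off $P_0w$ shows that
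\begin{equation}\label{rule}
|w_{\le j}|\,h\ \text{ is acceptable whenever }\n h_2\les\eta .
\end{equation}
By Bernstein's inequality, an acceptable $G$ of frequency $O(\mu)$ satisfies
\begin{equation}\label{bern}
\n G_2\les\eta\mu^{5/4}\sigma .
\end{equation}

\begin{lemma}\label{LEMpara}
The functions $P_j\delta(mUU)$ and $P_j\pr\,\delta(mU)-\pr(m_\flat P_jf)$ are acceptable.
\end{lemma}

\begin{proof}
For some $F$ of the form $m(u)U$,
\[
\delta(mUU)=Ff+O\big(|f|^2+|w||U||f|+|w_{\le j}||U|^2+|w_{>j}||U|^2\big).
\]
The error is acceptable by \eqref{basic}, \eqref{rule} and $\n{wU}_2\les\n f_2$. Moreover
\[
P_j(Ff)=P_j(F_{\le j+5}f_{\le j+3})+\sum_{i>j+3}P_j(F_{>i-3}P_if).
\]
By \eqref{calc}, the first term is $O(b_j\mu^{3/4}\sigma)$ in $L^2$ and the sum is $O(\ep\mu^{-1/4}\sigma)$ in $L^1$.

For the second function put $h:=m(u+w_{\le j})-m(u)$. Then $|h|\les|w_{\le j}|$, $\n{\pr h}_2\les\mu^{3/4}\sigma$, and
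\[
\delta(mU)=m(u)f+hU_{\le j}+hR+O\big(|w_{>j}|(|U_{\le j}|+|R|)\big).
\]
The operator $P_j\pr$ is $\mu$ times a convolution with a kernel bounded in $L^1$. So the last two terms give acceptable contributions, by \eqref{basic} and \eqref{rule}. The function $\pr(hU_{\le j})=h\,\pr U_{\le j}+\pr h\,U_{\le j}$ is acceptable as well. Finally,
\begin{multline*}
P_j\pr(mf)-\pr(m_\flat P_jf)=\pr[P_j,m_\flat]f_{\le j+3}+P_j\pr\big((m-m_\flat)f_{\le j+3}\big)\\+\sum_{i>j+3}P_j\pr(m_{>i-3}P_if).
\end{multline*}
By \eqref{calc}, the first two terms are $O(b_j\mu^{3/4}\sigma)$ in $L^2$ and the sum is $O(\ep\mu^{-1/4}\sigma)$ in $L^1$.
\end{proof}

\subsection{Elliptic estimates for lapse and shift}
\begin{lemma}\label{LEMell}
For $1\le j\le J$ the function $\pr^2P_j\nu$ is acceptable. For $0\le j\le J$,
\begin{equation}\label{nu}
\n{\pr P_j\nu}_2\les\eta\mu^{1/4}\sigma .
\end{equation}
Consequently $\sigma\les\sigma_0+\La^{-3/4}\n f_2$, and $\n{P_j\nu}_4\les\sigma$ for $1\le j\le J$.
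\end{lemma}

\begin{proof}
By \eqref{red3}, Lemma \ref{LEMpara} and $\pr_a\gf_\flat^{ab}=0$,
\[
\triangle P_j\nu=(e-\gf_\flat)^{ab}\pr_a\pr_bP_j\nu+\text{acceptable}.
\]
Let $j\ge1$. On the support of $P_j$, the operator $\pr^2\triangle^{-1}$ agrees with convolution with a kernel bounded in $L^1$. Since $\n{e-\gf_\flat}_\infty\les\ep$, a Neumann series shows that $\pr^2P_j\nu$ is acceptable. Then \eqref{bern} gives \eqref{nu}.

For $j=0$ write $\triangle\nu=\pr\,\delta((e-\gf)\pr N)+\delta(mUU)$. The splittings in the proof of Lemma \ref{LEMpara}, with $\n{P_0w}_6\les\sigma$, give
\[
\n{P_0\delta((e-\gf)\pr N)}_2+\n{P_0\delta(mUU)}_{6/5}\les\eta\sigma .
\]
Here we used that $Ff_{\le3}$ is $O(\ep\sigma)$ in $L^1$. This proves \eqref{nu} for $j=0$.

Frequencies $i>J$ contribute at most $C\La^{-3/4}\n f_2$ to $\sigma$. So $\sigma\les\sigma_0+\La^{-3/4}\n f_2+\eta\sigma$, and we absorb the last term. The $L^4$ bound follows from \eqref{nu} and Bernstein's inequality.
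\end{proof}

\subsection{Conclusion of the proof of \eqref{low}}
Consider the finite quantity
\[
X:=\sup_I\sigma_0+\La^{-3/4}\sup_I\EE^{1/2}+J^{-1/4}\max_{1\le j\le J}2^{-j/4}\n{P_j\gamma}_{L^4_IL^4}.
\]
By Lemma \ref{LEMell}, $\sigma\les X$ almost everywhere in $I$, and $\n{\omega_j}_{L^4_I}\les(J\mu)^{1/4}X$ for $j\le J$.

Let $4\le j\le J$ and $(\phi,\psi)=P_j(\gamma,\delta p)$. Apply $\pr P_j$ to the difference of the equations \eqref{red1}, and $P_j$ to the difference of the equations \eqref{red2}. By Lemmas \ref{LEMpara} and \ref{LEMell}, $(\phi,\psi)$ solves \eqref{wave} with coefficients $\beta_\flat,c_\flat,d_\flat$ and with $(\pr G_1,G_2)$ acceptable. Since $G_1$ has frequency about $\mu$, the pair $(\mu G_1,G_2)$ is acceptable too. By \eqref{acc} and \eqref{short},
\begin{align*}
\n{G'}_{L^1_IL^2}&\les\theta^2\mu^{3/4}X,\\
j^{1/4}\mu^{1/2}\n{G''}_{L^{4/3}_IL^{4/3}}&\les J^{1/4}\mu^{1/2}|I|^{1/2}\n{\omega_j}_{L^4_I}\les\theta\mu^{3/4}X,\\
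j^{1/2}\mu\n{G'''}_{L^2_IL^1}&\les(J|I|)^{1/2}\mu^{3/4}X\le\theta\mu^{3/4}X .
\end{align*}
Lemma \ref{LEMlin} therefore bounds the contribution of $j$ to $X$ by $C\sigma_0(t_0)+C\theta X$.

For $j\le3$ the same equations and \eqref{bern} give $\n{\pr_tP_j(\pr\gamma,\delta p)}_2\les\sigma$. Integration in time and Bernstein's inequality lead to the same bound. Frequencies $j>J$ contribute at most $C\La^{-3/4}\sup_I\EE^{1/2}$. Hence
\[
X\les\sigma_0(t_0)+\La^{-3/4}\sup_I\EE^{1/2}+\theta X,
\]
and \eqref{low} follows for small $\theta$.\qed

\appendix
\section{Regular data and harmonic coordinates}\label{APP}

\subsection{Proof of Lemma \ref{LEMdense}}
Let $\mathcal X$ be the space of pairs $z=(h,k)$ with $h\in\dot H^1$ and $W:=(\pr h,k)\in H^1$. Put $g=e+h$, apply $|D|^{-1}$ to \eqref{constraints}, and separate the linear terms in \eqref{gauge} and \eqref{constraints}. These equations become $Lz=\mathcal N(z)$, where
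\[
Lz=\Big(\Div h-\tfrac12\pr\tr h,\ \tr k,\ |D|^{-1}(\Div\Div h-\triangle\tr h),\ |D|^{-1}\Div k\Big).
\]
The map $\mathcal N$ is a sum of terms $m\,hW$, $|D|^{-1}\pr(m\,hW)$ and $|D|^{-1}(mWW)$. Since $WW\in L^{6/5}\cap L^2$, it is smooth from a neighbourhood of $0$ in $\mathcal X$ to $H^1$, and it vanishes to second order at $0$.

Regard $L$ as a multiplier of order zero acting on $(|D|h,k)$. Its symbol maps $\R^{12}$ to $\R^8$, and its kernel is the four-dimensional space of pairs of transverse traceless tensors. So the symbol is surjective, and its Moore-Penrose inverse defines a bounded right inverse $\mathcal G:H^1\to\mathcal X$. The map $\mathrm{id}-\mathcal G\mathcal N$ has a smooth local inverse $\Theta$, and small $z$ is admissible exactly when $z=\Theta(z')$ with $z'\in\ker L$.

Schwartz functions are dense in $\ker L$, so it suffices to show that $\Theta(z')$ is regular when $z'$ is Schwartz. The map $\Theta$ commutes with translations, rotations and the dilations $(h,k)\mapsto(h(\lambda x),\lambda k(\lambda x))$ near the identity. The orbit of $z'$ under this group is smooth in $\mathcal X$, hence so is the orbit of $\Theta(z')$. Thus $W$ stays in $L^2$ under repeated application of $\pr_a$, $x^a\pr_b-x^b\pr_a$ and $x^a\pr_a$. This is the required regularity.\qed

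\subsection{Proof of Lemma \ref{LEMharm}}
Transport the initial coordinates $\bar x$ along the normals. By Theorem \ref{KRS2}(1), in these coordinates $g(t)-g(0)$ is smooth in $t$ with values in every $H^r$. Since $\pr_a\gf^{ab}=0$ at $t=0$, the equation $\triangle_g(\bar x+\xi)=0$ has a unique solution $\xi(t)\in\dot H^1$. It vanishes at $t=0$, and $\pr\xi$ is smooth in $t$ with values in every $H^r$. As long as $x=\bar x+\xi$ is a diffeomorphism, it defines coordinates satisfying \eqref{gauge}, with shift $-\dot\xi\in\dot H^1$.

Assume that this holds on $[0,t^*]$, with $\n U_{H^1}\le\ep^{2/3}$. Then $\n{u-u_*}_\infty\les\ep^{2/3}$, and all terms $mUU$ are $O(\ep^{4/3})$ in $L^{6/5}\cap L^2$. So Theorem \ref{KRS2}(1), \eqref{ricci} and \eqref{red3} give
\[
\n p_{H^1}+\n{\pr^2g}_2+\n{\pr N}_{H^1}\les\ep .
\]
By \eqref{red1}, $\n{\pr\dot g}_2\les\ep$, and hence $\n{\pr g}_2\les\ep$. This improves the assumed bound. The differential of $x$ stays uniformly nondegenerate and $\xi$ is bounded. Thus $x$ remains a proper local diffeomorphism of $\R^3$, and so a diffeomorphism. By continuity we can take $t^*=1$.\qed

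\end{document}
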